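# Acylindrically hyperbolic quotients of subgroups of Out(F_n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every subgroup of $\mathrm{IA}_n(\mathbb Z/3)\le\mathrm{Out}(F_n)$, $n\ge3$, is, modulo its centre, a canonical subdirect product of at most $2n-4$ acylindrically hyperbolic groups. We prove a virtual version for the outer automorphism group of any torsion-free hyperbolic group. Consequently, every subgroup of $\mathrm{Out}(F_n)$ that is not virtually abelian is SQ-universal and has infinite-dimensional bounded cohomology in degrees 2 and 3. No finite generation is assumed.

## 1. Introduction

Write $\mathrm{IA}_n$ for the finite index subgroup of $\mathrm{Out}(F_n)$ acting trivially on $H_1(F_n;\mathbb Z/3)$. Bounded cohomology has trivial real coefficients, and $EH^q_b$ is the kernel of $H^q_b\to H^q$.

### Previous results

For subgroups of mapping class groups that are not virtually abelian, Bestvina–Fujiwara [BFu] proved that $H^2_b$ is infinite-dimensional, and Dahmani–Guirardel–Osin [DGO] proved SQ-universality.

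A subgroup of $\mathrm{Out}(F_n)$ containing a fully irreducible element is virtually cyclic or acylindrically hyperbolic, by Bestvina–Feighn [BFe]; see also [Ha]. Genevois–Horbez [GeH] proved that $\mathrm{Aut}(F_n)$ is acylindrically hyperbolic. For $\mathrm{Out}(G)$ with $G$ torsion-free hyperbolic, Horbez [Ho] proved the Tits alternative.

For general subgroups of $\mathrm{Out}(F_n)$, the best result on bounded cohomology that I know is due to Handel and Mosher [HM1, HM2]: a *finitely generated* subgroup is virtually abelian or its $H^2_b$ contains $\ell^1$.

The main theorem of [HM2], Theorem C, treats finitely generated nonabelian subgroups of $\mathrm{IA}_n$ with finitely many attracting laminations and abelian restrictions to invariant proper free factors. It gives a nonelementary hyperbolic action of a finite index subgroup $N$ in which the loxodromics of $[N,N]$ are WWPD. The authors mention a WPD version under stronger hypotheses, which they do not prove there.

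### New results

The *finite radical* of an acylindrically hyperbolic group is its largest finite normal subgroup.

**Theorem 1.** *Let $n\ge3$ and let $\Gamma$ be any subgroup of $\mathrm{IA}_n$. There is a unique finite set of normal subgroups $N_1,\dots,N_k$ of $\Gamma$, none containing another, such that:*

1. *each $Q_i=\Gamma/N_i$ is acylindrically hyperbolic with trivial finite radical;*
2. *$N_1\cap\dots\cap N_k$ is the centre of $\Gamma$.*

*Moreover $k\le 2n-4$, and this bound is attained. Every epimorphism from $\Gamma$ onto an acylindrically hyperbolic group with trivial finite radical factors through some $Q_i$.*

The empty intersection is $\Gamma$, so $k=0$ exactly when $\Gamma$ is abelian. It follows that a nontrivial subgroup of $\mathrm{IA}_n$ is acylindrically hyperbolic if and only if no two nontrivial normal subgroups, equal or not, commute.

For nonabelian $\Gamma$, pull back an acylindrical action of $Q_1$. This gives a nonelementary action of $\Gamma$ itself, without parabolics, in which every loxodromic is WPD in $Q_1$ and hence WWPD in $\Gamma$. Thus the three extra hypotheses of Theorem C, the passage to $N$, and the restriction to $[N,N]$ are unnecessary for these conclusions. We do not discuss its auxiliary assertion about strong axes.

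**Theorem 2.** *Let $G$ be a torsion-free hyperbolic group and $\Gamma$ any subgroup of $\mathrm{Out}(G)$ or $\mathrm{Aut}(G)$. Some finite index subgroup of $\Gamma$ maps, with virtually solvable kernel, onto a subdirect product of finitely many acylindrically hyperbolic groups.*

**Corollary 3.** *Let $\Gamma$ be a subgroup of $\mathrm{Out}(F_n)$ that is not virtually abelian, or a group as in Theorem 2 that is not virtually solvable. Then:*

1. *$\Gamma$ is SQ-universal: every countable group embeds in a quotient of $\Gamma$.*
2. *There is a free subgroup $F\le\Gamma$ of rank two such that restriction $EH^q_b(\Gamma)\to H^q_b(F)$ is onto for every $q\ge2$. In particular, $EH^2_b(\Gamma)$ and $EH^3_b(\Gamma)$ have dimension continuum.*

### Method and credit

Section 3 turns a weak form of WPD and a chain condition into an acylindrically hyperbolic quotient. Sections 5 and 6 verify this criterion in the two cases needed for an induction on rank. The main new tool is the elementary Lemma 4.1.

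The induction follows the one-edge/multi-edge division of [HM2]. Crossing of splittings comes from Scott [Sc], and our filling sets are analogous to the filling paths of [HM5]. Steps 4 and 5 in Section 5 are modelled on Guirardel and Levitt's use of transverse coverings to study stabilisers of trees; see [GH].

In Section 6, the idea of applying [BBF] to the automorphic images of one element is from [GeH]. The use of Whitehead graphs follows Stallings [St] and Bestvina–Bridson–Wade [BBW]. Section 8 adapts the small cancellation idea of [DGO, Theorem 6.14].

## 2. Conventions and quoted results

Throughout, $G$ is a noncyclic torsion-free hyperbolic group, identified with $\mathrm{Inn}(G)$. Centralisers of nontrivial elements are cyclic and malnormal, noncyclic subgroups contain $F_2$, and free factors are hyperbolic.

A *free splitting* is a simplicial tree, not a point, with a minimal $G$-action and trivial edge stabilisers. Vertices of valence two are allowed. There are no inversions.

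A *free factor system* $\mathcal F=\{[G_1],\dots,[G_p]\}$ comes from a decomposition $G=G_1*\dots*G_p*F_r$ with all $G_i\ne1$. It is *proper* if $\mathcal F\neq\{[G]\}$. A proper system is *sporadic* if $(p,r)$ is $(2,0)$ or $(1,1)$, and *nonsporadic* otherwise.

An *$\mathcal F$-splitting* is a free splitting in which all $G_i$ are elliptic. It is a *Grushko tree* if their conjugates are exactly its nontrivial vertex stabilisers. An *$\mathcal F$-free factor* is $G$ or a point stabiliser of an $\mathcal F$-splitting. It is *proper* unless it is $G$, trivial, or conjugate to some $G_i$.

By the Kurosh theorem, $\mathcal F$-free factors are closed under intersection. Chains of them, and chains of free factor systems, have bounded length. Hence every subset of $G$ lies in a smallest $\mathcal F$-free factor, and some finite subset has the same smallest factor.

The group $\mathrm{Out}(G,\mathcal F)$ consists of the outer automorphisms fixing every $[G_i]$. An element of it is *fully irreducible* if no positive power fixes the conjugacy class of a proper $\mathcal F$-free factor.

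Let $D$ be a nonempty proper subset of the edges at a vertex $v$ of a free splitting, with $hD\cap D=\emptyset$ for all $1\neq h\in G_v$. To *pull off* $D$ is to detach each $gD$ from $gv$ and attach it to a new vertex, joined to $gv$ by a new edge. The result is cocompact and has no leaves. It is a free splitting with the same nontrivial vertex stabilisers.

We use the following results. A few others are stated where they are needed.

**(Q1) Chain conditions** [GL1]. For a finite family $\mathcal H$ of finitely generated subgroups, let $\mathrm{Mc}(\mathcal H)\le\mathrm{Out}(G)$ consist of the classes acting on each member of $\mathcal H$ as conjugation by some element of $G$. For $W\subset G$, let $\mathrm{Fix}(W)\le\mathrm{Aut}(G)$ be its pointwise stabiliser. Both families of groups satisfy the descending chain condition.

**(Q2) Hyperbolicity** [HM5]. Let $\mathcal F$ be nonsporadic. Let $\mathrm{FS}$ be the graph of $\mathcal F$-splittings up to equivariant homeomorphism, two being adjacent when one collapses onto the other. Then $\mathrm{FS}$ is connected and hyperbolic.

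**(Q3) Subgroup classification** [GH, Theorem 1]. For nonsporadic $\mathcal F$, any subgroup of $\mathrm{Out}(G,\mathcal F)$ contains a fully irreducible element or virtually fixes the conjugacy class of a proper $\mathcal F$-free factor.

**(Q4) Train tracks** [BH, FM]. Let $\mathcal F$ be nonsporadic and let $\Phi$ represent a fully irreducible element. There are a metric Grushko tree $T$, a number $\lambda>1$, and a map $f:T\to T$ taking vertices to vertices, such that $f(gx)=\Phi(g)f(x)$ and $f^k$ is a homothety of ratio $\lambda^k$ on each edge. Some iterate maps every edge over every orbit of edges.

The map $f$ is a quasi-isometry, so it has bounded cancellation. Summing a geometric series gives a constant $C$ such that $f^k([x,y])$ lies within $C\lambda^k$ of $[f^kx,f^ky]$.

**(Q5) Projection systems** [BBF, Theorems A and B]. Let $\mathcal C(Y)$, $Y\in\mathbf Y$, be graphs uniformly quasi-isometric to $\mathbb R$, with points $\pi_Y(X)\in\mathcal C(Y)$ for $X\ne Y$. Put $d'_Y(X,Z)=d(\pi_YX,\pi_YZ)$. Suppose that for some $\theta$:

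- $d'_Y(X,Z)>\theta$ implies $d'_X(Y,Z)\le\theta$;
- for all $X,Z$, only finitely many $Y$ have $d'_Y(X,Z)>\theta$.

Then the $\mathcal C(Y)$ embed isometrically in a hyperbolic space, with uniformly bounded nearest point projections onto one another. The construction is equivariant under any group preserving the data.

**(Q6) Properties of $\mathrm{IA}_n$.** An element of $\mathrm{IA}_n$ fixes every conjugacy class of free factors that is periodic under it [HM3, Part II]. Virtually solvable subgroups of $\mathrm{IA}_n$ are abelian [BFH, HM4].

**(Q7) Acylindrical hyperbolicity** [Os, DGO]. A group that is not virtually cyclic and has a loxodromic WPD element is acylindrically hyperbolic. The property passes to finite index subgroups and to the quotient by the finite radical. In a nonelementary acylindrical action, infinite normal subgroups act nonelementarily, and the stabiliser of the endpoint pair of a loxodromic is virtually cyclic.

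## 3. A criterion

Let $\Gamma$ act on a geodesic hyperbolic space $X$ with base point $o$. For a loxodromic $\phi$, put
$$P_\phi(R,M)=\{\gamma\in\Gamma: d(\gamma\phi^io,\phi^io)\le R\text{ for all }|i|\le M\}.$$
A subgroup $K$ *controls* $\phi$ if for every $R$ there is $M$ such that finitely many left cosets of $K$ cover $P_\phi(R,M)$. This does not depend on $o$.

If $K$ and $L$ control $\phi$, so does $K\cap L$. So do the groups $\phi^{\pm1}K\phi^{\mp1}$, because $\phi^{\mp1}P_\phi(R,M+1)\phi^{\pm1}\subset P_\phi(R,M)$.

**Lemma 3.1.** *Let $\phi,\psi$ be independent loxodromics controlled by $K,L$. Suppose that $\phi$ normalises $K$ and $\psi$ normalises $L$. Then $K\cap L$ controls a loxodromic.*

*Proof.* Put $\chi=\phi^{2m}\psi^{2m}$, and let $\sigma$ be the sequence
$$\psi^{-2m}o,\dots,\psi^{-1}o,\ o,\ \phi o,\dots,\phi^{2m}o.$$
For large $m$, its $\chi$-translates concatenate to a quasigeodesic with constants independent of $m$. So $\chi$ is loxodromic, and $\sigma$ lies within a distance $D$ of a geodesic $\beta$ from $\chi^{-M}o$ to $\chi^Mo$, with $D$ independent of $m$ and $M\geq1$.

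By hyperbolicity there is $c=c(X)$ with the following property. If $\gamma$ moves the ends of $\beta$ by at most $R$, then for some $t_\gamma$ we have $d(\gamma\beta(s),\beta(s+t_\gamma))\le c$ for all $s$ outside two end segments. Both $|t_\gamma|$ and the lengths of these segments are bounded in terms of $R$ and $X$.

Given $m$ and $R$, take $M$ large and divide $P_\chi(R,M)$ into finitely many classes according to $\lfloor t_\gamma\rfloor$. If $\gamma,\gamma'$ lie in the same class, then $\gamma^{-1}\gamma'$ moves each point of $\sigma$ by at most $R_1=2c+1+2D$. Thus
$$\gamma^{-1}\gamma'\in \phi^mP_\phi(R_1,m)\phi^{-m}\cap\psi^{-m}P_\psi(R_1,m)\psi^m .$$
Since $R_1$ is independent of $m$ and $R$, we can fix $m$ at the outset so that finitely many left cosets of $K\cap L$ cover this set. ∎

**Proposition 3.2.** *Let $\mathcal K$ be a family of subgroups of $\Gamma$ that is closed under conjugation and finite intersections and satisfies the descending chain condition. Suppose that $K_0\in\mathcal K$ has bounded orbits and controls a loxodromic. Then there is $N\lhd\Gamma$ with $N\le K_0$ such that $\Gamma/N$ is virtually abelian or acylindrically hyperbolic.*

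*Proof.* Choose $K$ minimal among the members of $\mathcal K$ contained in $K_0$ that control some loxodromic, and let $\phi$ be such a loxodromic. By minimality, $\phi$ normalises $K$. Since $K$ has bounded orbits, it moves all the points $\phi^io$ by a uniformly bounded amount. So it fixes the endpoints $\phi^\pm$.

We claim that an element $\gamma$ fixing one endpoint fixes both. Say it fixes $\phi^+$. Then $d(\gamma\phi^io,\phi^io)\le R$ for some $R$ and all $i\ge0$, so $\phi^{-i}\gamma\phi^i\in P_\phi(R,M)$ for $i\ge M$. By control, $\phi^{-i}\gamma\phi^i=\phi^{-j}\gamma\phi^j\kappa$ for some $i\ne j$ and $\kappa\in K$. Hence the loxodromic $\gamma^{-1}\phi^{j-i}\gamma=\phi^j\kappa\phi^{-i}$ fixes $\phi^\pm$. This proves the claim.

Let $\Gamma_\phi$ be the stabiliser of $\{\phi^+,\phi^-\}$.

*Case 1: $\Gamma_\phi=\Gamma$.* There is $R$ such that every element fixing both endpoints can be multiplied on the right by a power of $\phi$ so as to lie in $\bigcap_MP_\phi(R,M)$. Hence $K\langle\phi\rangle$ has finite index in $\Gamma$. Let $N$ be the commutator subgroup of its normal core. Then $N\le K$ and $\Gamma/N$ is virtually abelian.

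*Case 2: $\Gamma_\phi\neq\Gamma$.* For $\gamma\notin\Gamma_\phi$, the claim shows that $\phi$ and $\gamma\phi\gamma^{-1}$ are independent. Lemma 3.1 and minimality give $K\le\gamma K\gamma^{-1}$. The same holds for $\gamma^{-1}$, so $\gamma$ normalises $K$. The complement of a proper subgroup generates $\Gamma$, so $K$ is normal.

We may assume that $X$ is a graph. Let $X'$ be a sufficiently large bounded neighbourhood of the union of all geodesics between points of $\Gamma o$. It is an invariant, quasi-isometrically embedded subgraph. Since $K$ is normal, its orbits in $X'$ are uniformly bounded, so $X'\to X'/K$ is a quasi-isometry. Thus $\Gamma/K$ acts nonelementarily on the hyperbolic graph $X'/K$, and control says that $\phi K$ is WPD. Take $N=K$ and apply (Q7). ∎

By (Q1), for $\Gamma\le\mathrm{Out}(G)$ we may use the family of groups $\Gamma\cap\mathrm{Mc}(\mathcal H)$. For $\Gamma\le\mathrm{Aut}(G)$ we may use the groups $\Gamma\cap\mathrm{Fix}(W)$.

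## 4. Crossing

Let $A$ be an edge of a free splitting $S$ with base vertex $x$. Partition $G=A^+\sqcup A^-$ according to the side of $A$ containing $gx$. Since edge stabilisers are trivial, changing $x$ changes these sets only by finite sets. The same is true of subdividing $S$, or collapsing other orbits of edges.

Edges $A,B$ of two free splittings *cross* if all four sets $A^\pm\cap B^\pm$ are infinite. We need three facts.

* **(C1)** Edges of the same tree do not cross.
* **(C2)** If $A$ crosses two edges of a tree, it crosses every edge between them.
* **(C3)** An edge $A$ crosses only finitely many edges of a given free splitting.

The first two follow from the nesting of sides in a tree. For (C3), fix an edge $B$ and a locally finite Cayley graph of $G$. Only finitely many Cayley edges join $A^+$ to $A^-$. Enclose them in a finite connected subgraph $Z_A$, and define $Z_B$ likewise. For all but finitely many $g$, the graphs $Z_A$ and $gZ_B$ are disjoint, say with $gZ_B\subset A^+$ and $Z_A\subset gB^+$. Then no Cayley edge leaves $A^-\cap gB^-$, so this set is empty. There are finitely many orbits of edges $B$, and (C3) follows.

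For $\Theta\in\mathrm{Aut}(G)$, let $\Theta S$ be the tree $S$ with the action $g*x=\Theta^{-1}(g)x$. Write $\Theta A$ for $A$ regarded as an edge of $\Theta S$. Its sides are $\Theta(A^\pm)$, so automorphisms preserve crossing.

Now fix a nonsporadic $\mathcal F$. A finite set $U\ni1$ is *filling* if $\langle U\rangle$ fixes no point in any $\mathcal F$-splitting. A pair $(S,S')$ of $\mathcal F$-splittings *carries* a set $\Omega\subset G$ if there are edges $A\subset S$ and $B\subset S'$ such that $A$ crosses $gB$ for every $g\in\Omega$. In that case $(\Theta S,\Theta S')$ carries $\Theta(\Omega)$.

**Lemma 4.1.** *Let $U$ be filling.*

1. *If $(S,S')$ carries $U\Omega$ and $d_{\mathrm{FS}}(S,S_1)\le1$, then $(S_1,S')$ carries $\Omega$.*
2. *If $(S,S')$ carries $\Omega U$ and $d_{\mathrm{FS}}(S',S_1')\le1$, then $(S,S_1')$ carries $\Omega$.*

*Proof.* Let $A,B$ witness the hypothesis of (1). If $S_1$ collapses onto $S$, the same edges work, since $1\in U$.

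Suppose that $S$ collapses onto $S_1$. Each edge $u^{-1}A$, $u\in U$, crosses all the edges $gB$, $g\in\Omega$. By (C2), so does every edge of the convex hull of $U^{-1}A$. If this hull collapsed to a point of $S_1$, that point would be fixed by $U$. So one of its edges survives in $S_1$, proving (1).

Part (2) follows, because $(S,S')$ carries $\Omega$ exactly when $(S',S)$ carries $\Omega^{-1}$. ∎

## 5. Relatively fully irreducible automorphisms

**Theorem 5.1.** *Let $\mathcal F$ be nonsporadic and $\phi\in\mathrm{Out}(G,\mathcal F)$ fully irreducible. After replacing $\phi$ by a power, there is a finite set $U\subset G$ such that $K=\mathrm{Out}(G,\mathcal F)\cap\mathrm{Mc}(\{\langle U\rangle\})$ has the following properties.*

1. *$\phi$ is loxodromic on $\mathrm{FS}$ and is controlled by $K$.*
2. *$K$ fixes a vertex of $\mathrm{FS}$.*
3. *The kernel of $K\to\prod_i\mathrm{Out}(G_i)$ is abelian.*

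*Proof.* Take $\Phi,T,f$ from (Q4). Pass to a power and change $\Phi$ by an inner automorphism, so that $f$ maps every edge over every orbit of edges and some edge $e$ lies in the interior of $f(e)$. Then $\ell=\bigcup_kf^k(e)$ is a line on which $f$ acts as a homothety. Put
$$\Omega_k=\{g:ge\subset f^k(e)\},\qquad V_0=\Big\langle\bigcup_k\Omega_k\Big\rangle,\qquad V=\langle g: g\ell\cap\ell\text{ contains an edge}\rangle .$$
The sets $\Omega_k$ are finite, increasing, and contain $1$.

**Step 1: the set $U$.** Clearly $V_0\le V$. If $g\ell\cap\ell$ contains an edge, then $\Phi(g)\ell\cap\ell$ contains some $he$, so $h$ and $\Phi(g)^{-1}h$ lie in $V_0$. Thus
$$\Phi(V)\le V_0\le V.$$

The line $\ell$ crosses some orbit of oriented edges twice, so $V$ contains an element that is hyperbolic in $T$. The smallest $\mathcal F$-free factor $H$ containing $V$ satisfies $\Phi(H)\le H$. Since chains are bounded, $\Phi(H)=H$, and full irreducibility gives $H=G$. Hence $G$ is also the smallest factor containing $\Phi(V)$, and so the smallest containing $V_0$. Therefore $\Omega_k$ is filling for large $k$.

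Next, $\mathrm{Fix}(V)\le\mathrm{Fix}(V_0)\le\mathrm{Fix}(\Phi V)$. These groups are equal, since otherwise the groups $\mathrm{Fix}(\Phi^{-k}V)$ would form an infinite strictly descending chain. By (Q1) again, $\mathrm{Fix}(\Omega_k)=\mathrm{Fix}(V)$ for large $k$.

After passing to a further power, which changes neither $\ell$ nor $V$, we may assume that
$$U:=\Omega_1\text{ is filling},\qquad \mathrm{Fix}(U)=\mathrm{Fix}(V).$$
The sets $U_i=\Phi^i(U)$, $i\in\mathbb Z$, are all filling. Applying $f$ to $ge\subset f^k(e)$ gives $\Phi(\Omega_k)U\subset\Omega_{k+1}$. Hence
$$U_{k-1}\cdots U_1U_0\subset\Omega_k. \tag{5.1}$$

**Step 2: an edge crossing a long segment.** Let $W_j=U_{-j}^{-1}\cdots U_{-1}^{-1}$. By (5.1), $e\subset f^j(we)$ for every $w\in W_j$.

The combinatorial diameter of $W_je$ increases strictly with $j$. Indeed, $W_{j+1}e$ contains both $W_je$ and its translate by an element of the filling set $U_{-j-1}^{-1}$ that moves its circumcentre.

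So for large $j$ there are $w_1,w_2\in W_j$ and points $y_s\in w_se$, as far apart as we wish, with $f^j(y_1)=f^j(y_2)$. The map $f^j$ stretches the lines $L_s=w_s\ell$ by $\lambda^j$. By bounded cancellation, $L_s\cap[y_1,y_2]$ has length at most $C$. We can therefore fix $j$ and an edge $A$ of $T$ separating $L_1$ from $L_2$.

Put $T_i=\Phi^iT$. The map $f^{j+k}:T_{j+k}\to T$ is $G$-equivariant, and it sends each $L_s$ onto a line containing $f^k(e)$.

Let $B$ be an edge of $f^k(e)$. For each side of $A$ and each side of $B$, some ray of $L_1$ or $L_2$ lies in the former and maps into the latter. This ray meets some vertex orbit infinitely often, so the corresponding intersection of subsets of $G$ is infinite. Thus $\Phi^{j+k}A$ crosses $B$. Using (5.1) and applying powers of $\Phi$, we obtain:
$$(T_{b+j},T_a)\text{ carries }U_{b-1}\cdots U_a\qquad\text{for all }a<b. \tag{5.2}$$

**Step 3: proof of (1).** If $d(T_{k+j},T)\le k$, then (5.2) and Lemma 4.1 show that $(T,T)$ carries $\{1\}$, contrary to (C1). So $\phi$ is loxodromic.

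Let $R$ be a positive integer, $S=T_{R+1+j}$ and $S'=T_{-R}$. By (5.2), the pair $(S,S')$ carries $U_R\cdots U_0\cdots U_{-R}$. Suppose that $[\Theta]\in\mathrm{Out}(G,\mathcal F)$ moves both $S$ and $S'$ by at most $R$. Applying Lemma 4.1 $R$ times on each side shows that $(\Theta^{-1}S,\Theta^{-1}S')$ carries $U$. So there are edges $A'\subset S$ and $B'\subset S'$ such that $A'$ crosses $\Theta(u)B'$ for all $u\in U$.

Changing $\Theta$ by an inner automorphism, we may take $B'$ in a fixed finite set of orbit representatives. Since $1\in U$, (C3) leaves finitely many possibilities for $A'$. It then leaves finitely many for each $\Theta(u)$, because edge stabilisers are trivial. So $\Theta|_U$ takes finitely many values, and $[\Theta]$ lies in one of finitely many left cosets of $K$.

**Step 4: proof of (2).** The union $Y=V\ell$ is a subtree. Its translates cover $T$, and $gY\cap Y$ contains an edge exactly when $g\in V$. Call $y\in Y$ a *contact vertex* if it lies in some $gY$ with $g\notin V$.

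We claim that $V\cap G_y\ne1$ at every contact vertex. Otherwise we can pull off the set of edges of $Y$ at $y$. In the new tree, $Y$ lifts to a $V$-invariant subtree containing no new edge. Collapsing the old edges gives an $\mathcal F$-splitting in which $V$ is elliptic, contrary to Step 1.

Every element of $K$ has a representative $\Theta\in\mathrm{Fix}(V)$. At a contact vertex, $\Theta(G_y)$ is a vertex stabiliser containing $V\cap G_y\neq1$, so $\Theta(G_y)=G_y$.

Suppose that $ty=y'$ with $y,y'\in Y$. Then $\Theta(t)y=y'$. This is clear if $t\in V$. Otherwise $y$ and $y'$ are contact vertices, and it follows from $\Theta(t)G_y\Theta(t)^{-1}=G_{y'}$.

Consequently $gy\mapsto\Theta(g)y$, for $g\in G$ and $y\in Y$, is a well-defined simplicial map $T\to T$. The same construction for $\Theta^{-1}$ gives its inverse. Thus $[\Theta]$ fixes $T$.

**Step 5: proof of (3).** For a contact vertex $y$, let $C_y\le G_y$ be the centraliser in $G$ of $V\cap G_y$. It is cyclic, possibly trivial.

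Let $\Theta\in\mathrm{Fix}(V)$ represent an element of the kernel in (3). It acts on $G_y$ as conjugation by some $z_y\in C_y$, so it fixes $C_y$ pointwise.

Since $T$ is connected, $G$ is generated by $V$ and the elements $t\notin V$ with $ty=y'$ for some contact vertices $y,y'$. For such $t$, apply $\Theta$ to $tht^{-1}$ for $h\in G_y$. This shows that $t^{-1}z_{y'}^{-1}\Theta(t)z_y$ centralises $G_y$. Hence $\Theta(t)=atb$ with $a\in C_{y'}$ and $b\in C_y$.

If $\Theta'$ is another such automorphism and $\Theta'(t)=a'tb'$, then
$$\Theta\Theta'(t)=a'a\,t\,bb'=\Theta'\Theta(t).$$
So $\Theta$ and $\Theta'$ commute. ∎

Together with Proposition 3.2, this gives the following.

**Corollary 5.2.** *Let $\mathcal F$ be nonsporadic and let $\Gamma\le\mathrm{Out}(G,\mathcal F)$ contain a fully irreducible element. Then $\Gamma$ has a quotient $Q$, virtually abelian or acylindrically hyperbolic, such that $\Gamma\to Q\times\prod_i\mathrm{Out}(G_i)$ has abelian kernel.*

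## 6. Groups containing many inner automorphisms

**Theorem 6.1.** *Suppose that $G$ is freely decomposable. Let $E\le\mathrm{Aut}(G)$, and suppose that $J=E\cap\mathrm{Inn}(G)$ is noncyclic and lies in no free factor other than $G$. Then $E$ has an acylindrically hyperbolic quotient into which $J$ injects.*

In this section $\mathcal F$ is the system of one-ended Grushko factors of $G$. It is $\mathrm{Aut}(G)$-invariant, and every free splitting is an $\mathcal F$-splitting. Edges have length one, and $|g|_S$ denotes translation length.

Some finite subset $\{a_i\}\subset J$ fixes no point in any free splitting. By Serre's lemma, in each free splitting one of the elements $a_i$, $a_ia_j$ is hyperbolic. Let $\mathcal A$ consist of those among them that are hyperbolic in Grushko trees.

For a vertex $v$ of a Grushko tree, the *Whitehead graph* $\mathrm{Wh}_v$ has as vertices the edges at $v$. Two of them are joined if some translate of the axis of an element of $\mathcal A$ contains both. The next lemma is a form of Whitehead's cut vertex lemma.

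**Lemma 6.2.** *There is a Grushko tree $T$ with the following property. Let $d$ be an edge at a vertex $v$, and partition the other edges at $v$ into nonempty sets $D,D'$ with $D$ finite. Then some edge of $\mathrm{Wh}_v$ joins $D$ to $D'$.*

*Proof.* Every orbit of edges meets the axis of some element of $\mathcal A$. So the number of edge orbits is at most $\sum_{a\in\mathcal A}|a|_T$. Among the trees with a given value of this sum, choose $T$ with the most edge orbits. Suppose the property fails. Shrinking $D$, we may assume that it is a finite component of $\mathrm{Wh}_v-d$.

We first show that the $G_v$-translates of $D\cup\{d\}$ are pairwise disjoint. Assume $G_v\ne1$. This group is torsion-free and acts freely on $\mathrm{Wh}_v$, so finite nonempty sets of vertices have trivial stabiliser. The component $W$ of $\mathrm{Wh}_v$ containing $D$ is infinite. Otherwise, pulling off $W$ and collapsing the old edges would make every element of $\mathcal A$ elliptic. Thus $d\in W$, and $W\setminus D$ is connected and infinite.

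Let $1\ne h\in G_v$. If $hd\in D$, then $hD$ is a finite component of $W-hd$, so it misses $W\setminus D$. This gives $hD\subset D\setminus\{hd\}$, which is impossible. Hence $hd\notin D$, and similarly $d\notin hD$. So $D$ and $hD$ are distinct components of $\mathrm{Wh}_v-\{d,hd\}$. This proves disjointness.

Now pull off $D\cup\{d\}$, creating a vertex $m$, and then pull $D$ off $m$. Every axis through $m$ uses $d$ and exactly one of the two new edges. So collapsing the orbit of $d$ restores all the lengths $|a|_T$. The result is a Grushko tree, because $m$ has trivial stabiliser and the other end of $d$ is not in its orbit. It has one more edge orbit than $T$, a contradiction. ∎

Fix this tree $T$. Stabilisers of ends are cyclic, so $J$ acts nonelementarily on $T$. Conjugate the elements of $\mathcal A$ within $J$ so that their axes have no common ends, and take a product of high powers. We obtain a hyperbolic element $g\in J$ whose axis contains a translate of every pair of edges that are joined in a Whitehead graph. Fix an edge $B$ on this axis.

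**Lemma 6.3.** *An edge $A$ of a free splitting $S$ crosses at most one of the edges $g^kB$.*

*Proof.* Suppose not. By (C2) and (C3), the edges of $T$ crossed by $A$ form a finite subtree $H$. It contains a translate of every pair of edges joined in a Whitehead graph.

Let $v$ be a leaf of $H$ and $d$ the edge of $H$ at $v$. Use $v$ as base vertex. For each edge $c$ at $v$, let $c^+\subset G$ be its side away from $v$.

If $c\ne d$, then $c^-\supset d^+$ meets both sides of $A$ in infinite sets. Since $A$ does not cross $c$, the set $c^+$ is contained, up to a finite set, in exactly one of $A^\pm$. This partitions the edges $c\ne d$ into sets $D^+$ and $D^-$.

Choose an equivariant map $T\to S$ taking edges to edge paths. Base $S$ at the image of $v$, which we may suppose lies on the positive side of $A$. Only finitely many edges map over $A$. So $G_v\subset A^+$, and $c^+\subset A^+$ for all but finitely many $c$. Thus $D^-$ is finite, and it is nonempty since $d^-\cap A^-$ is infinite. The set $D^+$ is also nonempty. This is clear if $v$ has infinite valence; otherwise $G_v=1$ and we use that $d^-\cap A^+$ is infinite.

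By Lemma 6.2, some $c\in D^+$ and $c'\in D^-$ are joined in $\mathrm{Wh}_v$. Some translate $hA$ crosses both. Each side of $hA$ then meets $c^+$ and $c'^+$, and hence $A^+$ and $A^-$, in infinite sets. This contradicts (C1). ∎

Let $S$ be a Grushko tree. Parametrise the axis of $g$ in $S$ so that $g$ acts by $t\mapsto t+1$. For a hyperbolic element $h$ not commuting with $g$, let $p_S(h)\in\mathbb R$ be the projection of its attracting end to this axis.

**Lemma 6.4.** *For any two such elements $h,h'$, the number $p_S(h)-p_S(h')$ varies by at most $8$ as $S$ ranges over all Grushko trees.*

*Proof.* Choose an edge $A$ on the axis of $g$ in $S$. Put the origins at the midpoints of $A$ and $B$, and let their positive sides face the attracting end of $g$. Set $u(h)=\lfloor p_T(h)\rfloor-\lfloor p_S(h)\rfloor$. Note that $\lfloor p_S(h)\rfloor\ge i$ exactly when $h^N\in g^iA^+$ for all large $N$, and similarly in $T$.

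The sets $A^+\cap g^kB^+$ and $A^-\cap g^kB^-$ contain infinitely many powers of $g$. So by Lemma 6.3, for every integer $k$ with at most one exception, one of the inclusions $A^+\subset g^kB^+$ and $g^kB^+\subset A^+$ holds up to a finite set. The first makes $k$ a lower bound for $u$, and the second makes it an upper bound.

Hence any two values of $u$ differ by at most $2$. So $p_S(h)-p_S(h')$ is within $4$ of $p_T(h)-p_T(h')$. ∎

*Proof of Theorem 6.1.* Let $\mathbf Y$ be the set of subgroups $\langle\Theta(g)\rangle$, $\Theta\in E$, and write $g_Y\in J$ for a generator of $Y$. All members have the same index in their centralisers, so distinct members do not commute. Let $Y_S$ be the axis of $Y$ in a Grushko tree $S$. For $X,Z\ne Y$, put
$$d^S_Y(X,Z)=\frac{\operatorname{diam}\operatorname{proj}_{Y_S}(X_S\cup Z_S)}{|g_Y|_S},\qquad d_Y=\sup_Sd_Y^S .$$
The functions $d_Y$ are $E$-equivariant. Lemma 6.4, transported by automorphisms, gives $d_Y\le d^S_Y+8$ for every $S$.

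First, $d_Y(X,X)\le10$. To see this, choose $S$ minimising $|g_X|_S$. The minimum is the same for $g_Y$, so $|g_X|_S\le|g_Y|_S$. The two axes overlap in length at most $|g_X|_S+|g_Y|_S$, since otherwise a nontrivial commutator would fix an edge. Thus $d^S_Y(X,X)\le2$.

Next suppose $d_Y(X,Z)>30$. In every $S$, the projections of $X_S$ and $Z_S$ to $Y_S$ are separated by a gap longer than $2|g_Y|_S$. Every path from $Z_S$ to $X_S$ runs through this gap. So the projection of $Z_S$ to $X_S$ lies in that of $Y_S$, and $d_X(Y,Z)\le10$. Moreover, $g_Y$ takes an edge of the bridge between $X_T$ and $Z_T$ to another edge of that bridge. For fixed $X,Z$, this leaves finitely many $Y$.

Let $\mathcal C(Y)$ be the graph with vertex set $\mathbf Y\setminus\{Y\}$ in which $X,Z$ are adjacent if $d_Y(X,Z)\le30$. Send each vertex $X$ to the midpoint of its projection to $Y_T$, measured in units of $|g_Y|_T$. Adjacent vertices have images at distance at most $30$. Vertices whose images are at distance at most $1$ are adjacent. The element $g_Y$ translates the image by $1$. So the graphs $\mathcal C(Y)$ are uniformly quasi-isometric to $\mathbb R$, and $g_Y$ is loxodromic on $\mathcal C(Y)$.

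With $\pi_Y(X)=X$, the hypotheses of (Q5) hold for $\theta=1$. We obtain an action of $E$ on a hyperbolic space containing all the $\mathcal C(Y)$. Distinct $\mathcal C(Y)$ have bounded projections onto each other. So for each $R$ and large $M$, every element of $P_g(R,M)$ preserves $\mathcal C(\langle g\rangle)$ and therefore sends $g$ to $g^{\pm1}$. Thus $E\cap\mathrm{Fix}(g)$ controls $g$.

Choose a $J$-conjugate $g'$ of $g$ not commuting with $g$. The loxodromics $g,g'$ are independent. By Lemma 3.1, $K_0=E\cap\mathrm{Fix}(g,g')$ controls a loxodromic. It fixes the vertex $\langle g'\rangle$ of $\mathcal C(\langle g\rangle)$, and $K_0\cap J=1$. Proposition 3.2 gives a quotient into which $J$ injects. This quotient contains $F_2$, so it is acylindrically hyperbolic. ∎

## 7. Proofs of Theorems 1 and 2

Let $\mathcal D$ be the class of groups having finitely many normal subgroups, possibly none, whose quotients are acylindrically hyperbolic and whose intersection is virtually solvable. It is closed under passing to finite index subgroups. Virtually solvable groups are closed under extensions, so we have:

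$(*)$ *If a group has finitely many quotients in $\mathcal D$ whose kernels have virtually solvable intersection, then it is in $\mathcal D$. The same holds with "virtually in $\mathcal D$" throughout.*

### 7.1. Free groups

We prove by induction on $n$ that every subgroup of $\mathrm{IA}_n$, and of its preimage in $\mathrm{Aut}(F_n)$, is in $\mathcal D$. The case $n=1$ is trivial.

**Outer automorphisms.** Let $\Gamma\le\mathrm{IA}_n$. Choose $\mathcal F$ maximal among the proper free factor systems with finite $\Gamma$-orbit. By (Q6), $\Gamma\le\mathrm{Out}(F_n,\mathcal F)$. Restrictions to invariant free factors act trivially on homology mod 3, so the induction hypothesis applies to them.

Suppose $\mathcal F$ is nonsporadic. If the class of a proper $\mathcal F$-free factor $H$ had finite orbit, then $[H]$ and the $[G_i]$ not conjugate into $H$ would form a larger proper system with finite orbit. So $\Gamma$ contains a fully irreducible element, by (Q3). Corollary 5.2, induction and $(*)$ give $\Gamma\in\mathcal D$.

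Suppose $\mathcal F$ is sporadic. Then $\Gamma$ preserves the unique $\mathcal F$-splitting $S$ with one orbit of edges. It preserves the orientation of the quotient edge, since it acts trivially on homology mod 3. The preimage of $\Gamma$ in $\mathrm{Aut}(F_n)$ acts on $S$, and the stabiliser of an edge $[v,w]$ maps isomorphically onto $\Gamma$. Restriction gives a homomorphism
$$\Gamma\to\mathrm{Aut}(G_v)\times\mathrm{Aut}(G_w).$$
For a free product of two vertex groups this is injective. For an HNN extension with $w=tv$, its kernel embeds in the centre of $G_v$ by $\Theta\mapsto t^{-1}\Theta(t)$. Again induction and $(*)$ give $\Gamma\in\mathcal D$.

**Automorphisms.** Let $E$ lie in the preimage of $\mathrm{IA}_n$, and put $J=E\cap\mathrm{Inn}(F_n)$. We have just shown that $E/J\in\mathcal D$. If $J$ is cyclic, apply $(*)$.

Otherwise, the smallest free factor $H$ containing $J$ is $E$-invariant. Theorem 6.1, applied to the image of $E$ in $\mathrm{Aut}(H)$, gives an acylindrically hyperbolic quotient $Q$ into which $J$ injects. Then $E\to Q\times E/J$ is injective, and $(*)$ completes the induction.

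*Proof of Theorem 1.* Take normal subgroups $N_i$ witnessing $\Gamma\in\mathcal D$, and enlarge them so that the quotients $Q_i$ have trivial finite radical. Their intersection $Z$ is still virtually solvable. For every $\gamma\in\Gamma$, the group $\langle Z,\gamma\rangle$ is virtually solvable, hence abelian by (Q6). So $Z$ is central. Each $Q_i$ has trivial centre, so $Z$ is the centre of $\Gamma$.

Let $\Gamma/N$ be any acylindrically hyperbolic quotient with trivial finite radical. By (Q7), no two of its nontrivial normal subgroups commute. So if $N$ contains the intersection of two normal subgroups of $\Gamma$, it contains one of them. Since $Z\le N$, we get $N_i\le N$ for some $i$.

After discarding repeated and nonminimal members, the $N_i$ are therefore exactly the minimal such subgroups $N$. This argument applies to any family satisfying (1) and (2). It proves both uniqueness and the factorisation property.

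The same observation shows that $M_i=\bigcap_{j\ne i}N_j$ has nontrivial image in $Q_i$. So $M_i$ contains a free group $L_i$ of rank two that injects into $Q_i$. For $i\neq j$ and $y\in L_j$, the map $x\mapsto[x,y]$ is a homomorphism $L_i\to Z$. Hence the groups $[L_i,L_i]$ commute pairwise. They generate their direct product, as one sees in $\prod_iQ_i$.

Horbez and Wade [HW] proved that, for $n\ge3$, the largest number of factors in a direct product of nonabelian free subgroups of $\mathrm{Out}(F_n)$ is $2n-4$. So $k\le2n-4$. Intersecting the factors of a largest such product with $\mathrm{IA}_n$ gives a group with $k=2n-4$. ∎

### 7.2. Hyperbolic groups

We use two known facts.

First, every subgroup of a mapping class group of a surface of finite type is virtually in $\mathcal D$. Indeed, by [Iv], a finite index subgroup maps with abelian kernel to a finite product of mapping class groups of subsurfaces, so that each image is trivial or contains a pseudo-Anosov element. By [BFu], each image is virtually cyclic or acylindrically hyperbolic. Nonorientable surfaces are handled by lifting to the orientation cover.

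Second, let $G$ be one-ended and not a closed surface group. Its canonical cyclic JSJ tree $\Sigma$, which may be a point, has the following properties [Bo, Le, GL2].

- The action of $G$ on $\Sigma$ extends to $\mathrm{Aut}(G)$.
- In $G$, edge stabilisers are cyclic, and segments of length three have trivial stabiliser.
- Each noncyclic vertex group $G_v$ is hyperbolic. Either it is free, or the stabiliser of $v$ in $\mathrm{Aut}(G)$ has finite image in $\mathrm{Out}(G_v)$.
- A finite index subgroup of $\mathrm{Out}(G)$ maps with abelian kernel to a finite product of mapping class groups.

By $(*)$, it follows that for every one-ended $G$, all subgroups of $\mathrm{Out}(G)$ are virtually in $\mathcal D$.

**Lemma 7.1.** *Let $E\le\mathrm{Aut}(G)$ with $J=E\cap\mathrm{Inn}(G)$ noncyclic. Then $J$ injects into a quotient of $E$ that is virtually in $\mathcal D$.*

*Proof.* Restrict to the smallest free factor containing $J$. By Theorem 6.1, we may then assume that $G$ is one-ended. If $G$ is a closed surface group, then $\mathrm{Aut}(G)$ is the extended mapping class group of the punctured surface, and $E$ itself will do. Otherwise consider $\Sigma$.

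Suppose that some $g\in J$ is hyperbolic in $\Sigma$. We argue as in the one-edge case of [HM2]. For large $M$ and $\Theta\in P_g(R,M)$, the elements $g$ and $\Theta(g)$ translate a long common segment by the same amount in the same direction. So $g^{-1}\Theta(g)$ fixes a segment of length three, and $\Theta(g)=g$. Thus $E\cap\mathrm{Fix}(g)$ controls $g$.

A $J$-conjugate $g'$ not commuting with $g$ is independent of $g$. The group $E\cap\mathrm{Fix}(g,g')$ preserves both axes, so it has bounded orbits. Lemma 3.1 and Proposition 3.2 now apply as in the proof of Theorem 6.1.

Suppose instead that every element of $J$ is elliptic. Each finitely generated noncyclic subgroup of $J$ fixes a unique vertex, so $J$ fixes a unique vertex $v$. Then $E$ fixes $v$, and $J$ injects into the image $\bar E$ of $E$ in $\mathrm{Aut}(G_v)$. If $G_v$ is free, use §7.1. Otherwise $\bar E$ is a nonelementary subgroup of a finite extension of the hyperbolic group $G_v$, so it is acylindrically hyperbolic. ∎

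*Proof of Theorem 2.* We show that $\Gamma$ is virtually in $\mathcal D$, by induction on the minimal number of generators of $G$. Cyclic groups are a trivial case. By Lemma 7.1 and $(*)$, the statement for $\mathrm{Out}(G)$ implies the statement for $\mathrm{Aut}(G)$. We have already treated $\mathrm{Out}(G)$ for one-ended $G$.

Let $G$ be freely decomposable and $\Gamma\le\mathrm{Out}(G)$. The system of one-ended Grushko factors is proper and invariant. So we can choose $\mathcal F$ maximal among the proper systems with finite $\Gamma$-orbit. Pass to a finite index subgroup that fixes each $[G_i]$ and, in the sporadic case, the orientation of the quotient edge. By Grushko's theorem, the $G_i$ need fewer generators than $G$. The argument for outer automorphisms in §7.1 now applies, with "virtually in $\mathcal D$" in place of "in $\mathcal D$". ∎

## 8. Proof of Corollary 3

By Theorem 2 and (Q6), some finite index normal subgroup $\Gamma_0\lhd\Gamma$ has an epimorphism $\rho$ onto an acylindrically hyperbolic group $Q$. The group $Q$ is SQ-universal [DGO], hence so is $\Gamma_0$. SQ-universality passes to finite index overgroups [Ne]. This proves (1).

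For (2), we must construct classes on $\Gamma_0$ that survive transfer to $\Gamma$. We use two results.

- **[DGO, Theorem 4.42].** Let $Q$ act on a hyperbolic space with base point $o$. Let finitely many distinct subgroups $H_i$ act properly with quasiconvex orbits. Suppose that for every $\epsilon$ there is $R$ such that, whenever $H_io$ meets the $\epsilon$-neighbourhood of $cH_jo$ in a set of diameter at least $R$, we have $i=j$ and $c\in H_i$. Then $\{H_i\}$ is hyperbolically embedded in $Q$.
- **[FPS, Corollary 2].** For a hyperbolically embedded family, restriction $EH_b^q(Q)\to\bigoplus_iEH^q_b(H_i)$ is onto for all $q\ge2$.

**The subgroup $F$.** Let $\gamma_1=1,\dots,\gamma_m$ represent $\Gamma/\Gamma_0$, and put $\rho_i(x)=\rho(\gamma_ix\gamma_i^{-1})$. Fix a nonelementary acylindrical action of $Q$ on a countable hyperbolic graph with base point $o$.

Choose $a,b\in\Gamma_0$ such that $a_i=\rho_i(a)$ and $b_i=\rho_i(b)$ are independent loxodromics for every $i$. To find them, take a finitely supported symmetric random walk on $\Gamma_0$ whose image under each $\rho_i$ is nonelementary. Two independent samples have the required property with probability tending to one [TT].

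By acylindricity, two translates of the axes of the elements $a_i,b_i$ have bounded coarse overlap unless they have the same endpoints. The stabilisers of their endpoint pairs are virtually cyclic. So after replacing $a$ and $b$ by a common power, we may assume:

$(\dagger)$ *If $s,s'$ are among the $a_i,b_i$, and $csc^{-1}$ has the same ordered endpoints and stable length as $s'$, then $csc^{-1}=s'$.*

For a large integer $t$, let $F=\langle x,y\rangle$, where
$$x=a^{t}b^{t^2}a^{t^3}b^{t^4},\qquad y=a^{t^5}b^{t^6}a^{t^7}b^{t^8}.$$
Write a reduced word in $x,y$ as an alternating product of powers of $a$ and $b$, which we call syllables. Each exponent has absolute value in $[t^r/2,t^r]$ for a unique $r\in\{1,\dots,8\}$, the *order* of the syllable. Orders $2,3$ occur only in the middle of $x^{\pm1}$, and orders $6,7$ only in the middle of $y^{\pm1}$.

Under each $\rho_i$, these words trace quasigeodesics with constants independent of $t$. So $F$ is free of rank two, and each $\rho_i$ embeds it with quasi-isometrically embedded orbits.

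**Claim.** *Fix $t$ sufficiently large. Suppose that $\rho_i(F)o$ meets the $\epsilon$-neighbourhood of $c\rho_j(F)o$ in a set whose diameter is large in terms of $\epsilon$. Then $c\in\rho_i(F)\,c_0\,\rho_j(F)$, where $c_0$ conjugates $(a_j,b_j)$ to $(a_i,b_i)$.*

*Proof.* We obtain two of the above quasigeodesics that fellow travel along many letters $x^{\pm1},y^{\pm1}$, at a distance independent of $t$ and $\epsilon$.

All syllables are long. So each syllable in this portion has long overlap with a syllable of the other path, and their axes have the same endpoints. Consecutive syllables have axes with different endpoints. Therefore matched syllables begin and end within a distance independent of $t$, and for large $t$ they have the same order.

It follows that the two middle syllables of some letter are matched with the two middle syllables of the same letter in the other path. Say this letter is $x^{\pm1}$; the case of $y^{\pm1}$ is identical. Multiply $c$ on the left and right by elements of $\rho_i(F)$ and $\rho_j(F)$, so that both occurrences correspond to the path from $1$ to $x$.

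Put $p=a^tb^{t^2}$ and $c_0=\rho_i(p)^{-1}c\rho_j(p)$. Then $c_0$ takes the ordered endpoints of $a_j,b_j$ to those of $a_i,b_i$. The corresponding stable lengths differ by $O(t^{-2})$. They belong to a fixed finite set, so they are equal for large $t$. By $(\dagger)$, $c_0$ conjugates $(a_j,b_j)$ to $(a_i,b_i)$, and hence $c=c_0$. ∎

**The transfer.** Choose a set $I\ni1$ of indices representing the simultaneous conjugacy classes of the pairs $(a_i,b_i)$. The centraliser $C_i$ of $\langle a_i,b_i\rangle$ in $Q$ is finite. By the Claim and [DGO], the subgroups $H_i=\rho_i(F)\times C_i$, $i\in I$, form a hyperbolically embedded family.

Let $q\ge2$ and $\beta\in H^q_b(F)=EH_b^q(F)$. By [FPS], there is $\alpha\in EH^q_b(Q)$ that restricts on $H_1$ to the pullback of $\beta$ under $H_1\to F$, and to zero on the other $H_i$. Inner automorphisms act trivially on bounded cohomology. So $(\rho_i^*\alpha)|_F$ equals $\beta$ if $(a_i,b_i)$ is conjugate to $(a_1,b_1)$, and is zero otherwise.

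The transfer of $\rho^*\alpha$ is a class in $EH^q_b(\Gamma)$ whose restriction to $\Gamma_0$ is $\sum_i\rho_i^*\alpha$. Its restriction to $F$ is therefore a positive multiple of $\beta$. This proves surjectivity.

Finally, $H^2_b(F_2)$ and $H^3_b(F_2)$ have dimension continuum; degree two is classical, and for degree three see [FPS, Corollary 3]. Since $\Gamma$ is countable, the last assertion follows. ∎
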